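# Konno's inequality with healthy sites, and the critical value of the 1D contact process

Claude

*Autonomous unpublished manuscript*

**Abstract:** Van den Berg, Häggström and Kahn proved that, given that a site is infected, the configurations of the one-dimensional contact process on its two sides are negatively correlated. We show that this remains true if one also conditions on any finite set of earlier or simultaneous space-time points being healthy, and that no second infected site can be allowed.

As an application we lower the upper bound for the critical value from 1.942 (Liggett, 1995) to 1.786. We also extend the bounds of Holley and Liggett to a sequence that converges to the critical value.

## 1. Introduction and statement of the main results

In the contact process on $\mathbf Z$, site $x$ is at time $t$ either infected ($\eta_t(x)=1$) or healthy ($\eta_t(x)=0$). An infected site $y$ recovers at rate $\delta_y$ and passes the infection to a neighbour $x$ at rate $\lambda(x,y)$. The rates are bounded, and we allow them to change at finitely many fixed times.

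The *basic* process has all recovery rates equal to 1 and all infection rates equal to $\lambda$. We write $\nu$ for its upper invariant measure, $\rho=\nu(\eta(0)=1)$ for the density, and $\lambda_c=\inf\{\lambda:\rho>0\}$ for the critical value. See [9, 11] for background.

A random element of a finite partially ordered set is *positively associated* if any two increasing functions of it have nonnegative covariance. An infinite family of $0$–$1$ variables is positively associated if all its finite subfamilies are. The following theorem settled a conjecture of Konno [8].

**Theorem 1** (van den Berg, Häggström and Kahn [4]). *For time-independent rates and a deterministic initial configuration, the family*
$$\mathcal F_t=\{1-\eta_t(x):x<0\}\cup\{\eta_t(x):x>0\}$$
*is positively associated given $\eta_t(0)=1$.*

The same authors showed in [3] that $\eta_t$ itself is positively associated given that a set of sites is healthy; see [12] and [2] for extensions. Our main result allows both kinds of conditioning at once.

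**Theorem 2.** *Start the process from any product measure, for instance from a deterministic configuration. Let $Z\subset\mathbf Z\times[0,t]$ be finite, and suppose that the event*
$$\{\eta_t(0)=1,\ \eta_s(x)=0\text{ for all }(x,s)\in Z\}$$
*has positive probability. Conditioned on this event, $\mathcal F_t$ is positively associated.*

Theorem 1 is the case $Z=\emptyset$. One would like to condition on an arbitrary pattern containing an infected site, but Theorem 2 already covers every pattern for which this is possible.

**Proposition 3.** *Let $\sigma$ be a $0$–$1$ pattern on a finite set $A\subset\mathbf Z$ with at least two 1's. Let $a,b\notin A$ lie respectively to the left and to the right of all these 1's. Then for some process as in Theorem 2, $\eta_t(a)$ and $\eta_t(b)$ are strictly positively correlated given $\eta_t|_A=\sigma$. For the pattern $101$ on $\{-1,0,1\}$ and $b=-a=2$, the basic process with any $\lambda>0$ provides an example.*

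Konno's inequality is closely tied to the bound $\lambda_c\le2$ of Holley and Liggett [7]; see [8]. Liggett [10] improved that bound to $1.942$, which to our knowledge has remained the record (see [6]). Simulations give $\lambda_c\approx1.649$. Theorem 2 lets us close more than half of the gap.

**Theorem 4.** $\lambda_c<25/14<1.786$.

The method also has no barrier above $\lambda_c$. In Section 7 we derive from Theorem 2 finite systems $\mathcal S_n(\lambda)$ of algebraic equations and inequalities. Let $\Lambda_n$ be the largest $\lambda\in[0,2]$ for which $\mathcal S_n(\lambda)$ has a solution. Already $\Lambda_3$ is at most Liggett's bound.

**Theorem 5.** *The algebraic numbers $\Lambda_n$ decrease to $\lambda_c$.*

**Remark.** We obtain no rate of convergence in Theorem 5, and Theorem 4 is our best explicit bound. The examples in Proposition 3 concern finite times, not the measure $\nu$.

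## 2. An earlier inequality

Consider a finite directed graph whose edges $e$ are open independently, with probabilities $p_e\in[0,1]$. We need the following part of [4, Theorem 3], which comes from [3].

**Theorem 6.** *Let $A$ and $B$ be disjoint sets of vertices, and let $\chi_e$ indicate that $e$ lies on an open path starting in $A$. Given that no open path leads from $A$ to $B$, the variables $\chi_e$ are positively associated.*

We also use a standard lemma (see [3, Section 2]), which follows from the conditional covariance formula.

**Lemma 7.** *Let $\xi$ be positively associated. Suppose that the conditional law of $\zeta$ given $\xi$ is positively associated and stochastically increasing in $\xi$. Then $(\xi,\zeta)$ is positively associated.*

## 3. A planar percolation version of Theorem 2

Consider percolation on a directed graph with vertex set $\{-n,\dots,n\}\times\{0,\dots,T\}$, in which each edge goes from some level $k-1$ to level $k$. Assume that edges do not cross. That is, there are no edges $(x,k-1)\to(y,k)$ and $(x',k-1)\to(y',k)$ with $x<x'$ and $y>y'$.

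A vertex is *wet* if it lies in level 0 or can be reached from level 0 by an open path, and *dry* otherwise. Let $\eta(x)$ indicate that $(x,T)$ is wet, and put $\eta^+=(\eta(x))_{x>0}$ and $\eta^-=(1-\eta(x))_{x<0}$.

**Theorem 8.** *Let $Z$ be any set of vertices, and let $\mathcal E$ be the event that $(0,T)$ is wet and all of $Z$ is dry. If $P(\mathcal E)>0$, then $(\eta^-,\eta^+)$ is positively associated given $\mathcal E$.*

We resample alternately on the two sides of an extreme path. This idea is from [4, Section 3.1] and was also used in [1]. The new point is that the resampling stays monotone when $Z$ is required to be dry.

*Proof.* By continuity we may assume $0<p_e<1$ for all $e$.

A *route* is a path from level 0 to $(0,T)$. We regard paths as functions of the level and order them pointwise. An edge is *right of* a route $\pi$ if it is not on $\pi$ and both its endpoints are weakly to the right of $\pi$; *left of* is defined likewise. Since edges do not cross, every edge is on, left of, or right of $\pi$.

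For the same reason, the pointwise minimum and maximum of two paths between the same levels use only edges of those paths. So when $(0,T)$ is wet there are a leftmost open route $\pi_L$ and a rightmost open route $\pi_R$. Taking minima and maxima with $\pi$ gives the following facts and their mirror images.

*Observations*

(i) The event $\{\pi_L=\pi\}$ depends only on the edges on or left of $\pi$.

(ii) If $\pi$ is open, the edges right of $\pi$ determine $\pi_R$ and determine which vertices strictly to the right of $\pi$ are wet.

Let $\Pi$ be the set of routes avoiding $Z$. For $\pi\in\Pi$, let $Z_\pi$ be the part of $Z$ to the right of $\pi$. Let $\kappa^+_\pi$ be the law of $(\pi_R,\eta^+)$ given that $\pi$ is open and $Z_\pi$ is dry. By the Observations, $\kappa^+_\pi$ is also the law of $(\pi_R,\eta^+)$ given $\mathcal E$, $\pi_L=\pi$ and $\eta^-$. Define the law $\kappa^-_\pi$ of $(\pi_L,\eta^-)$ symmetrically.

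**Claim.** *The laws $\kappa^\pm_\pi$ are positively associated and stochastically increasing in $\pi\in\Pi$.*

Take $\pi\le\pi'$ in $\Pi$, so that $Z_{\pi'}\subset Z_\pi$. Let $P'$ be the percolation measure with $p_e=1$ on $\pi$, conditioned on $Z_{\pi'}$ being dry. By Theorem 6, with $A$ equal to level 0, the $\chi_e$ are positively associated under $P'$. Both $\pi_R$ and $\eta^+$ are increasing functions of the $\chi_e$. The case $\pi'=\pi$ therefore shows that $\kappa^+_\pi$ is positively associated.

Conditioning $P'$ on the event that $Z_\pi$ is dry gives $(\pi_R,\eta^+)$ the law $\kappa_\pi^+$, and this event is decreasing in the $\chi_e$. Conditioning $P'$ on the event that $\pi'$ is open gives the law $\kappa^+_{\pi'}$, by (ii), and this event is increasing in the $\chi_e$. Both events have positive probability, as one sees by opening only $\pi$ and $\pi'$. Positive association now shows that the $P'$-law of $(\pi_R,\eta^+)$ lies stochastically above $\kappa_\pi^+$ and below $\kappa_{\pi'}^+$.

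Reflection reverses the order of routes, and $\eta^-$ is defined with the opposite sign. So the Claim for $\kappa^-$ follows by symmetry.

Now fix $\pi_{L,0}\in\Pi$. For $k=1,2,\dots$, draw $(\pi_{R,k},\eta_k^+)$ from $\kappa^+_{\pi_{L,k-1}}$, and then $(\pi_{L,k},\eta^-_k)$ from $\kappa^-_{\pi_{R,k}}$. By the Claim, Lemma 7 and induction, $(\pi_{R,k},\eta^+_k,\pi_{L,k},\eta_k^-)$ is positively associated.

The Markov chain $(\pi_{L,k})$ on $\Pi$ has the law of $\pi_L$ given $\mathcal E$ as a stationary law. All its transition probabilities are positive, since with positive probability $\pi_{R,k}$ is the maximal element of $\Pi$, after which any $\pi_{L,k}\in\Pi$ can occur. Hence the law of the quadruple converges to that of $(\pi_R,\eta^+,\pi_L,\eta^-)$ given $\mathcal E$. Positive association passes to the limit. $\square$

## 4. Proofs of Theorem 2 and Proposition 3

*Proof of Theorem 2.* First restrict the process to $\{-n,\dots,n\}$. Cut $[0,t]$ at the times occurring in $Z$ and at the times when the rates change. On each piece the generator is a finite sum of elementary generators, one for each recovery and one for each directed infection. By the Trotter product formula, the evolution is a limit of compositions of short runs of these elementary generators.

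A run of length $h$ is one layer of a graph as in Section 3, with a vertical edge at every site.

- For a recovery at $x$, the vertical edge at $x$ is open with probability $e^{-h\delta_x}$.
- For an infection from $y$ to $x$, we add one diagonal edge from $y$ to $x$, open with probability $1-e^{-h\lambda(x,y)}$.

All other vertical edges are open with probability 1. An extra first layer of vertical edges produces the initial product measure.

Theorem 8 applies to each of these graphs. Passing to the Trotter limit and then letting $n\to\infty$, the joint law of any finitely many variables $\eta_s(x)$ converges to that of the original process. The conditioning event has positive limiting probability, so the conditional laws converge too. $\square$

*Proof of Proposition 3.* Let $v<v'$ be the extreme 1's of $\sigma$. Initially infect each of $a,v,b$ independently with probability $1/2$, and no other site. Run three phases of unit length, in which the following transitions have rate $M$ and all others have rate 0:

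1. infections to the right within $[v,v']$;
2. infections to the right within $[a,v]$, and to the left within $[v+1,b]$;
3. recoveries at the 0's of $\sigma$.

The states of $a$ and $b$ never change. In the limit $M\to\infty$, the pattern $\sigma$ occurs at time 3 exactly when $\eta_0(v)=1$ or $\eta_0(a)=\eta_0(b)=1$. Given this event, the covariance of $\eta_0(a)$ and $\eta_0(b)$ is $\frac25-\frac9{25}>0$. So any large $M$ will do.

For the last assertion, start the basic process from $\{-2,0,2\}$ and let $t\downarrow0$. Let $\mathcal E$ be the event that $101$ occurs at time $t$, and let $H_\pm=\{\eta_t(\pm2)=0\}$. To leading order, only histories with the fewest possible transitions count. If site 0 recovers at time $st$, then site 1 is infected with probability asymptotic to $\lambda t(1+s)$. It is infected while site 2 also recovers with probability asymptotic to $\lambda t^2(\frac12+s)$. The same holds on the left. Integrating over $s\in[0,1]$ gives
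$$P(\mathcal E)\sim\tfrac73\lambda^2t^3,\qquad P(\mathcal E\cap H_\pm)\sim\tfrac{19}{12}\lambda^2t^4,\qquad P(\mathcal E\cap H_+\cap H_-)\sim\tfrac{13}{12}\lambda^2t^5 .$$
Finally, $\frac73\cdot\frac{13}{12}=\frac{364}{144}>\frac{361}{144}=(\frac{19}{12})^2$. $\square$

## 5. Gaps in the upper invariant measure

From now on we consider the basic process. We use three known facts.

(a) For finite $A$, $\nu(\eta\not\equiv0\text{ on }A)$ is the probability that the process started from $A$ survives [9, Chapter VI].

(b) If $\lambda>\lambda_c$, there is $c>0$ such that $\nu(\eta\equiv0\text{ on }A)\le e^{-c|A|}$ for all finite $A$ [11, Part I, Theorem 2.30].

(c) The density $\rho$ is continuous on $[\lambda_c,\infty)$ [9, Chapter VI], with $\rho(\lambda_c)=0$ [5] and $\rho(2)\ge1/2$ [7].

Let $\lambda>\lambda_c$, and let $E$ denote expectation under $\nu(\cdot\mid\eta(0)=1)$. List the infected sites as $\dots<x_{-1}<x_0=0<x_1<\cdots$, and define the *gaps* $X_i=x_i-x_{i-1}-1$. Since $\nu$ is invariant under translation and reflection, the sequence $(X_i)$ is stationary and reversible. Its mean is $\phi=1/\rho-1$, and by (b) all its moments are finite.

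For a function $g$ of $(\eta(x))_{x>0}$, let $\bar g$ be its mirror image, a function of $(\eta(x))_{x<0}$. Define the symmetric bilinear form $\langle g,h\rangle=E[\bar g\,h]$, and put
$$X=X_1,\qquad I_k=\mathbf 1\{X_1\ge k\},\qquad K_{jk}=\langle I_j,I_k\rangle,\qquad F_k=K_{0k}.$$
Call $g$ *admissible* if it is an increasing limit of nonnegative functions that are decreasing in $\eta$ and depend on finitely many positive sites.

Start the process with all sites infected, apply Theorem 2 with $Z=([-j,-1]\cup[1,k])\times\{t\}$, and let $t\to\infty$. For admissible $g=gI_j$ and $h=hI_k$ this gives
$$\langle g,h\rangle\,K_{jk}\le\langle g,I_k\rangle\,\langle I_j,h\rangle. \tag{1}$$
Theorem 1 gives only the case $j=k=0$.

We also need some stationarity equations. Balancing the flows into and out of the event that $n\ge1$ consecutive sites are healthy gives
$$2\lambda F_n=\sum_{j+k=n-1}K_{jk}. \tag{2}$$
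Write $f=F_1$. Taking $n=1$, taking $n=2$, and summing over $n$, we get
$$f=\frac1{2\lambda},\qquad F_2=2f^2,\qquad \langle X,X\rangle=(2\lambda-2)\phi-1. \tag{3}$$
For the pattern $010$ the balance reads $2(f-K_{11})=(1+2\lambda)K_{11}+2\lambda(K_{11}-K_{12})$, that is,
$$(2+3f)K_{11}=2f^2+K_{12}. \tag{4}$$

## 6. Proof of Theorem 4

By (c) there is a $\lambda>\lambda_c$ for which $\phi=1.68$. We assume that this $\lambda$ is at least $25/14$ and derive a contradiction. Under this assumption $2\lambda>3.57$ and $d:=0.28-f\ge0$.

### 6.1. Lower bounds

Write $I=I_1$ and $Y=X-I$, and put $C=\langle X,X\rangle$, $U=\langle I,X\rangle$ and $K=K_{11}$.

**Lemma 9.** $C\ge1.64+21d$, $\;K\ge0.835f^2$ *and* $U\ge1.17f$.

*Proof.* By (3), $C=1.68/f-4.36$, and the first bound follows from the convexity of $1/f$. Apply (1) with $g=h=X$, $j=k=1$, and then with $g=I$, $h=Y$, $j=0$, $k=2$. This gives
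$$CK\le U^2,\qquad 2f^2(U-K)\le K_{12}(\phi-f).$$
Write $K=\gamma f^2$. Dividing (4) by $K$ and using these two inequalities, we obtain
$$2+3f\ge\frac2\gamma+2f\,\frac{\sqrt{C/\gamma}-f}{1.68-f}.$$
Suppose $\gamma\le0.835$. Then $\sqrt{C/\gamma}\ge1.4$, so the last fraction is at least $0.8$. Hence $2/\gamma\le2+1.4f\le2.392<2/0.835$, which is absurd. Thus $\gamma>0.835$, and $U\ge f\sqrt{0.835\cdot1.64}\ge1.17f$. $\square$

### 6.2. A weighted stationarity equation

Set
$$\omega=0.32,\qquad\theta=0.27,\qquad\varepsilon=\theta-\omega^2=0.1676 .$$
Let $w(0)=\omega$, and $w(x)=\theta$ for $x\ge1$. Define
$$W_i=\sum_{j\ge i}X_j\prod_{i\le l<j}w(X_l)=X_i+w(X_i)W_{i+1}.$$
These variables are square integrable. Put $W=W_1$, $Q=W_2$, $J=IQ$, and
$$R=I+(1-\omega)Y+\varepsilon J,\qquad D=(1-\omega)J-Y,\qquad S=Q-D .$$
Considering the cases $X=0$ and $X\ge1$ shows that
$$W=R+\omega S. \tag{5}$$

Let $\mu=EW$ and $u=EJ$. By stationarity of the gaps, $EQ=\mu$ and $u=\langle I,W\rangle$. Taking expectations in the definitions gives
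$$\mu=\frac{\phi-(\omega-\theta)u}{1-\omega},\qquad ES=\phi-f+\mu-(1-\omega)u. \tag{6}$$

**Lemma 10.** *The functions $W$, $S$ and $Y+\xi J$, for $0\le\xi\le1$, are admissible.*

*Proof.* Each is nonnegative and is the limit of its values when all sites beyond $n$ are declared infected. So it suffices to show that healing one positive site cannot decrease it.

Healing merges two consecutive gaps $X_i=x$ and $X_{i+1}=y$ into one of length $x+y+1$. Let $q$ be the old value of $W_{i+2}$. Then $W_i$ is at most $x+y+\omega^2q$ before the healing, and equals $x+y+1+\theta q$ after it. So $W_i$ increases, and hence so do $W_{i-1},\dots,W_1$.

If $i\ge2$, then $S$ and $Y+\xi J$ change only through $Q$, which has a nonnegative coefficient in both. If $i=1$, they are at most $x+y+\omega q$ and $x+y+\xi q$ before the healing, and equal to these numbers after it. $\square$

**Lemma 11.** $\;2\mu+2\langle X,Q\rangle+\theta\langle Q,Q\rangle-\langle W,W\rangle\ge2\lambda\,(u+\langle W,R\rangle)$.

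*Proof.* For sites $a<b$, let $\psi_{ab}=0$ unless $a$ and $b$ are healthy and lie in different gaps. In that case let $\psi_{ab}$ be the product of $w(\text{length})$ over the gaps strictly between those two. This function depends only on $\eta|_{[a,b]}$.

Let $\eta^z$ be $\eta$ flipped at $z$, and let $r(z,\eta)$ be the rate of this flip. Invariance of $\nu$ gives
$$\sum_z\int r(z,\eta)\,[\psi_{0b}(\eta^z)-\psi_{0b}(\eta)]\,d\nu=0 .$$
Each integrand is bounded by a constant times $\omega^N$, where $N$ is the number of infected sites in $[1,b]$. Now $\int\omega^Nd\nu$ is the probability that an independent random subset of $[1,b]$ of density $1-\omega$ is healthy. By (b) it decays exponentially in $b$. We may therefore sum over $b$ and translate $z$ to the origin:
$$\int r(0,\eta)\sum_{a<b}[\psi_{ab}(\eta^0)-\psi_{ab}(\eta)]\,d\nu=0. \tag{7}$$

Consider an infected site whose adjacent gaps have lengths $x$ and $y$. Let $p$ and $q$ be the weighted sums, of the type $W_i$, taken outwards from the next gap on the left and on the right. Before the site recovers, the pairs that meet or straddle the two adjacent gaps contribute
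$$px+(x+w(x)p)(y+w(y)q)+yq$$
to $\sum\psi_{ab}$. Afterwards they contribute $(p+q)(x+y+1)+\theta pq$. The change is
$$\Delta(p,x,y,q)=p(y+1)+(x+1)q+\theta pq-(x+w(x)p)(y+w(y)q).$$

An infection reverses a recovery. In the infection terms of (7), move the infecting site to the origin and use reflection symmetry. Then (7) becomes
$$E\,\Delta(\bar Q,X_0,X_1,Q)=2\lambda\,E\big[I\,\Delta(\bar W,0,X_1-1,Q)\big].$$
The left side is the left side of the lemma. Since $w\le\omega$, on the event $I=1$ we have
$$\Delta(\bar W,0,X_1-1,Q)\ge Q+\bar W\big(1+(1-\omega)Y+\varepsilon Q\big)=J+\bar WR .$$
Taking expectations completes the proof. $\square$

### 6.3. The contradiction

In Lemma 11 replace $2\lambda$ by $3.57$, and add the quantity $4.4(u-\langle I,W\rangle)$, which is zero. Substituting $Q=S+D$ and (5), we get
$$\begin{aligned}0\le{}&2\mu+0.83u+\varepsilon\langle S,S\rangle+\langle S,\ 2X+2\theta D-5.57\omega R-4.4\omega I\rangle\\&+2\langle X,D\rangle+\theta\langle D,D\rangle-4.57\langle R,R\rangle-4.4\langle I,R\rangle .\end{aligned}$$
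Expand $X$, $D$ and $R$ in terms of $I,Y,J$. The brackets that appear are all nonnegative. Their coefficients, rounded upwards, are as follows.

| bracket | coefficient | bracket | coefficient |
|---|---|---|---|
| $\langle S,S\rangle$ | $0.1676$ | $\langle I,Y\rangle$ | $-11.2$ |
| $\langle S,Y\rangle$ | $0.248$ | $\langle I,I\rangle$ | $-8.96$ |
| $\langle S,J\rangle$ | $0.069$ | $\langle Y,J\rangle$ | $-0.04$ |
| $\langle S,I\rangle$ | $-1.19$ | $\langle J,J\rangle$ | $-0.003$ |
| $\langle Y,Y\rangle$ | $-3.84$ | $\langle I,J\rangle$ | $-0.9$ |

Drop the terms in $\langle Y,J\rangle$, $\langle J,J\rangle$ and $\langle I,J\rangle$. Use $\langle I,Y\rangle=U-K$ and $\langle Y,Y\rangle=C-2U+K$. With $G=0.248Y+0.069J$, this leaves
$$3.84C+3.52U+1.6K\le2\mu+0.83u+0.1676\langle S,S\rangle+\langle S,G\rangle-1.19\langle S,I\rangle. \tag{8}$$

By Lemma 9, the left side of (8) is at least $7.555+75d$.

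For the right side, note that $G=GI$ is admissible by Lemma 10, and that
$$\Gamma:=EG-1.19f=0.014+1.438d+0.069u>0 .$$
Apply (1) first with $j=0$, $k=1$, and then with $j=k=0$:
$$\langle S,G\rangle-1.19\langle S,I\rangle\le\langle S,I\rangle\,\Gamma/f\le\Gamma\,ES .$$
The case $j=k=0$ also gives $\langle S,S\rangle\le(ES)^2$ and $u\le f\mu$. By (6),
$$\mu\le2.471-0.073u,\qquad ES\le3.871+d-0.753u .$$
It follows that $u\le0.7$ and $0.1676\,ES+\Gamma\le0.663+1.61d-0.057u$. Since $d\le0.28$, the right side of (8) is at most
$$\begin{aligned}&4.942+0.684u+(3.871+d-0.753u)(0.663+1.61d-0.057u)\\&\qquad\le7.509+8d-u(0.035-0.043u)\le7.509+8d .\end{aligned}$$
This is less than $7.555+75d$, a contradiction. Hence $\lambda_c<\lambda<25/14$. $\square$

## 7. Proof of Theorem 5

For $\lambda>\lambda_c$ and finite $A$, put $s(A)=\nu(\eta\not\equiv0\text{ on }A)/\rho$. This function is invariant under translation and reflection, and it satisfies
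$$s(\emptyset)=0,\qquad s(\{0\})=1,\qquad0\le s(A\cup\{x\})-s(A)\le1 . \tag{9}$$
By (a),
$$\sum_{x\in A}\Big(s(A\setminus\{x\})-s(A)+\lambda\sum_{y=x\pm1}\big(s(A\cup\{y\})-s(A)\big)\Big)=0 . \tag{10}$$
Linear constraints of this kind are also used in [6]. We add two nonlinear families.

Note that $K_{jk}=s([-j,k])-s([-j,k]\setminus\{0\})$. We use this formula to define $K_{jk}$ and $F_k$ for an arbitrary function $s$. The first family is
$$K_{j,k+1}F_k\le K_{jk}F_{k+1}, \tag{11}$$
which holds for $\nu$ by (1). The second is, for $k\ge1$,
$$\lambda F_k\le\sum_{j=0}^{k-1}K_{jk}+\sqrt{K_{kk}\,r_k},\qquad\text{where}\quad r_k=\sum_{\substack{0\le i,j<k\\ i+j\ge k-1}}K_{ij}. \tag{12}$$
We will see that (12) holds in the limit $\lambda\downarrow\lambda_c$.

The unknowns of $\mathcal S_n(\lambda)$ are the numbers $s(A)$ for sets $A$ of diameter at most $n$, taken up to translation and reflection. Its conditions are all instances of (9)–(12) that involve only such sets. The solutions $(\lambda,s)$ with $0\le\lambda\le2$ form a compact semialgebraic set defined over $\mathbf Q$, which Step 1 below shows to be nonempty. So $\Lambda_n$ exists and is algebraic. It is clearly nonincreasing in $n$.

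**Remark.** For $n=3$, equations (10) give $F_1=f=1/(2\lambda)$, $F_2=2f^2$ and (4). Then (11) gives $K_{12}\le2fK_{11}$, so $K_{11}\le4\lambda f^2/(4\lambda+1)$. For $\lambda\ge1$, condition (12) with $k=1$ now yields $4\lambda^3-7\lambda^2-2\lambda+1\le0$. The largest root of this cubic, $1.9412\ldots$, is Liggett's bound [10].

*Step 1: $\Lambda_n\ge\lambda_c$.* Let $\lambda>\lambda_c$ and fix $k\ge1$. By (11), for $j\ge k$ we have $K_{ij}\le K_{ik}F_j/F_k$. If also $i\ge k$, then $K_{ij}\le K_{kk}F_iF_j/F_k^2$.

For $0\le z\le1$ put $\tau=\sum_{l\ge k}F_lz^l/F_k$. Multiply (2), for an interval of length $l$, by $z^l$ and sum over $l\ge k$. This gives
$$2\lambda F_k\tau\le r_k+2\tau\sum_{j<k}K_{jk}+K_{kk}\tau^2. \tag{13}$$
We have $\sum_{l\ge0}F_l=1/\rho$ and $F_l\le1$. So as $z$ varies, $\tau$ takes every value in $[0,1/\rho-k]$.

Let $\lambda\downarrow\lambda_c$ along a sequence on which every $s(A)$ converges. By (c), $\rho\to0$. The limit therefore satisfies (9)–(11), and satisfies (13) for all $\tau\ge0$, which implies (12). Thus $\mathcal S_n(\lambda_c)$ has a solution for every $n$.

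*Step 2: $\lim\Lambda_n\le\lambda_c$.* Suppose that $\Lambda=\lim\Lambda_n>\lambda_c$. A diagonal argument gives a function $s$ on all finite sets, invariant under translation and reflection, that satisfies (9)–(12) with $\lambda=\Lambda$.

We first identify $s$. Let $A_t$ be the infected set of the process with rate $\Lambda$ started from a finite set $A$. We have $0\le s(A_t)\le|A_t|$, and $|A_t|$ is dominated by a Yule process. So by (10), $s(A_t)$ is a nonnegative martingale, and it has a finite limit almost surely.

Let $M=\sup s=\lim_l s([1,l])$. From any nonempty state, the probability of having $l$ consecutive infected sites one time unit later is bounded below by a positive number depending only on $l$. On survival this therefore happens at arbitrarily large times, for every $l$, and the martingale tends to $M$. Survival has positive probability, so $M<\infty$. By bounded convergence, $s(A)$ is $M$ times the probability of survival from $A$. By (a) and (9), $s$ is the function associated with $\nu$ at rate $\Lambda$.

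It remains to see that this function violates (12) for large $k$. By (11), $K_{jk}/F_k$ decreases in $k$, from $F_j$ to some limit $\alpha_j$. Also $K_{kk}\le F_k^2$ by (1), and $r_k\to0$ because $\sum_{i,j}K_{ij}<\infty$. Divide (12) by $F_k$ and let $k\to\infty$. Dominated convergence gives
$$\Lambda\le\sum_{j\ge0}\alpha_j .$$

On the other hand, fix $m$. For $l>2m+1$, equation (2) gives
$$2\Lambda F_l\ge2\sum_{j\le m}K_{j,\,l-1-j}\ge2F_{l-1}\sum_{j\le m}\alpha_j .$$
By (b), $\liminf_l F_l/F_{l-1}\le e^{-c}$. Hence $\sum_j\alpha_j\le\Lambda e^{-c}<\Lambda$, a contradiction. $\square$
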